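\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[small]{titlesec}
\usepackage[hmarginratio={1:1},textwidth=400pt]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\setlist[description]{leftmargin=\parindent,labelindent=\parindent}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}
\newenvironment{anumerate}{\begin{enumerate}[label=(\textit{\alph*})]}{\end{enumerate}}
\newenvironment{inumerate}{\begin{enumerate}[label=\normalfont(\roman*)]}{\end{enumerate}}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Leff}{\mathbf{L}_{\mathrm{Eff}}}
\newcommand{\Lkl}{\mathbf{L}_{\mathrm{Kl}}}
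\newcommand{\inj}{\mathsf{in}}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\wle}{\preccurlyeq}
\newcommand{\ask}{\mathsf{ask}}
\newcommand{\run}{\mathsf{run}}
\newcommand{\step}{\mathsf{step}}
\newcommand{\acc}{\mathsf{accept}}
\newcommand{\rej}{\mathsf{reject}}
\newcommand{\no}{\mathsf{no}}
\newcommand{\HA}{\mathsf{HA}}
\newcommand{\PA}{\mathsf{PA}}
\newcommand{\MA}{\mathsf{MA}}
\newcommand{\MP}{\mathsf{MP}}
\newcommand{\ECT}{\mathsf{ECT}_0}

\title{The propositional logic of realizability is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that the set of propositional formulas which are \emph{realizable} in
the sense of Kleene is undecidable, and in fact $\Sigma^0_1$-hard. The same
holds for its effective and uniform variants, and for the propositional logic of
the \emph{effective topos}. We also show that every consistent extension of
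$\HA+\MP+\ECT$ has an undecidable propositional logic.

The proof encodes first-order theories in a weakened entailment relation on the
effective tripos, and returns to ordinary entailment by a \emph{proto-fibrant
replacement}.
\end{abstract}

\section*{Introduction}

Kleene~\cite{kleene} assigned to every sentence of arithmetic a set of natural
numbers, its \emph{realizers}. A propositional formula is called
\emph{realizable} if the universal closures of all its arithmetical substitution
instances have realizers. Nelson~\cite{nelson} proved that the theorems of
intuitionistic logic are realizable, and Rose~\cite{rose} showed in 1953 that
the converse fails. The realizable formulas thus form a proper extension of
intuitionistic propositional logic, and it has been a long-standing problem
whether this logic is decidable; see Plisko's survey~\cite{plisko-survey}. The
question also arises for the variants in which the realizers have to be computed
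from the instance, or have to be independent of it. The strictest variant asks
for one realizer that works for all interpretations of the variables by sets of
numbers. This is validity in the effective tripos, or equivalently in the
internal logic of the effective topos~\cite{hjp,hyland}.

\medskip

We answer the question negatively for all these variants at once. From a Turing
machine we compute a propositional formula which is valid in the effective topos
if the machine halts, and has an unrealizable arithmetical instance if it does
not (Theorem~\ref{thm:main}). Both halves of the argument can be carried out in
Peano arithmetic, and this gives undecidability of the propositional logics of
Markov's arithmetic and its consistent extensions (Theorem~\ref{thm:ma}).

The method resembles Frey's presentation of realizability toposes as
localizations~\cite{frey}. There one compares a category of strict maps with a
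localization that has more morphisms, and represents the additional morphisms by
strict ones after replacing their codomain by a \emph{proto-fibrant} object. We
do the same with entailments between predicates. In Section~\ref{sec:weak} we
introduce \emph{weak entailments}, whose realizers must always be correct, but
have to terminate only for a distinguished class of interpretations. Certain
disjunctions turn out to have a proto-fibrant replacement which is again given
by a propositional formula (Proposition~\ref{prop:replacement}), so that weak
entailments into them can be expressed in the logic. In
Section~\ref{sec:formula} we translate a class of $\forall\exists$-theories into
such entailments. A recursive model of the theory refutes the translation
(Section~\ref{sec:refute}). If the theory has no model, then a realizer is
obtained by applying Herbrand's theorem to a structure whose elements are
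themselves realizers (Section~\ref{sec:realize}).

Our reduction gives a lower bound only. We do not determine whether any of the
realizability logics is recursively enumerable.

\subsection*{Related work.}

Further realizable formulas that are not intuitionistically provable were found
by Jankov, Ceitin, Varpakhovskii and others, and we refer
to~\cite{plisko-survey} for this literature. For \emph{predicate} logic,
Plisko~\cite{plisko-pred} proved that the set of realizable formulas is not
arithmetical. His proof depends on quantifiers, whereas our main task is to
simulate quantifiers without having them in the language. Almeida and
Knudstorp~\cite{ak} recently used tilings to show that the logics of problems of
Medvedev and Skvortsov are undecidable, which suggested trying tilings here.
Those logics are defined by set-theoretic functions rather than partial
recursive ones, and we do not use their results.

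Several ingredients of the proof are classical. Running two computations in
parallel, as in Lemma~\ref{lem:race}, is the idea behind Rose's counterexample.
The self-referential argument in Lemma~\ref{lem:diagonal} is of the kind used
for continuity theorems such as that of Kreisel, Lacombe and
Shoenfield~\cite{kls}. The undecidability of first-order logic without
substitution of variables is known from algebraic logic~\cite{maddux}, and the
encoding of machines by tilings is due to Wang~\cite{wang}. From~\cite{frey} we
take the notion of proto-fibrant replacement, but our proofs do not depend on
the theorems of that paper.

\section{The effective tripos and its propositional logics}

We work in a classical metatheory. We write $e\cdot x$ for the value of the
$e$-th partial recursive function at $x$, and $\hat t$ for an index of the
constant function with value $t$, computed from $t$. To \emph{race} two
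computations means to run them in alternating steps and to return the first
result that appears. The connectives act on subsets of $\N$ by
$\bot=\varnothing$ and
\begin{align*}
A\to B&=\{e\mid e\cdot a\text{ is defined and in }B\text{ for all }a\in A\},\\
A_1\wedge\dots\wedge A_n&=\{\langle a_1,\dots,a_n\rangle\mid a_i\in A_i
  \text{ for all }i\},\\
A_1\vee\dots\vee A_n&=\{\inj_i(a)\mid 1\leq i\leq n,\ a\in A_i\},
\end{align*}
where $\inj_i(a)=na+i-1$. Thus, relative to a given disjunction, \emph{every}
number has the form $\inj_i(a)$ for unique $i$ and $a$. The set
$\neg A=A\to\bot$ is $\N$ if $A$ is empty, and is empty otherwise.

A \emph{predicate} on a set $W$ is a family $A=(A_w)_{w\in W}$ of subsets of
$\N$. We write $A\leq B$ if some number lies in $A_w\to B_w$ for all $w\in W$,
and call $A$ and $B$ \emph{equivalent} if $A\leq B\leq A$. With the pointwise
connectives, the predicates on $W$ form a Heyting prealgebra, the fiber over $W$
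of the \emph{effective tripos}~\cite{hjp}. In particular the connectives respect
equivalence, and using Kleene's original coding of conjunction and disjunction
leads to equivalent predicates.

A \emph{valuation} $w$ assigns a set $w(v)\subseteq\N$ to each propositional
variable $v$, and thereby a set $\varphi_w$ to each propositional formula
$\varphi$. We regard formulas as predicates on the set of all valuations. Note
that $\varphi_w$ is nonempty precisely if $\varphi$ is classically true when the
nonempty sets $w(v)$ are read as `true'.

\begin{definition}
\begin{anumerate}
\item $\Leff$ is the set of formulas $\varphi$ such that some number lies in
$\varphi_w$ for all valuations $w$.
\item $\Lkl$ is the set of formulas $\varphi$ such that for every substitution
of arithmetical formulas for the variables of $\varphi$, the universal closure
of the result has a realizer.
\end{anumerate}
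\end{definition}

\begin{remark}\label{rem:variants}
A formula is \emph{uniformly realizable} if one number realizes all its closed
arithmetical instances, and \emph{effectively realizable} if a realizer can be
computed from the closed instance. Members of $\Leff$ are uniformly realizable,
uniformly realizable formulas are effectively realizable, and effectively
realizable formulas belong to $\Lkl$.
\end{remark}

We call a sequence $(w_n)_{n\in\N}$ of valuations \emph{arithmetical} if for
each variable $v$ the relation $t\in w_n(v)$ between $n$ and $t$ is
arithmetical. The next lemma is all that we need to know about $\Lkl$.

\begin{lemma}\label{lem:arith}
If $\varphi\in\Lkl$ and $(w_n)$ is arithmetical, then there is a total recursive
function $e$ with $e(n)\in\varphi_{w_n}$ for all $n$.
\end{lemma}
\begin{proof}
For each variable $v$ of $\varphi$, define the relation $t\in w_n(v)$ by a
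formula $\theta_v(n,t)$ without $\vee$ and $\exists$. Sentences without $\vee$
and $\exists$ have realizers precisely if they are true. Therefore the realizers
of $\exists t\,\neg\neg\theta_v(\bar n,t)$ are the pairs $\langle t,x\rangle$
with $t\in w_n(v)$ and $x$ arbitrary. As a predicate on $\N$, this is equivalent
to $n\mapsto w_n(v)$. Let $\psi(n)$ be the result of substituting these formulas
into $\varphi$. Then the predicate of realizers of $\psi(\bar n)$ is equivalent
to $n\mapsto\varphi_{w_n}$, and composing with a realizer of
$\forall n\,\psi(n)$ gives $e$.
\end{proof}

\section{Weak entailment and proto-fibrant replacement}\label{sec:weak}

From now on we fix a number $m\geq 2$ and variables $a_1,\dots,a_m$. Predicates
are on the set of all valuations unless we say otherwise.

The \emph{sort} of a valuation $w$ is the least $s$ such that
$w(a_s)\neq\varnothing$, and is $0$ if there is no such $s$. For each
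$J\subseteq\{0,\dots,m\}$ there is a formula $[J]$ with
\[
[J]_w=\begin{cases}\N&\text{if the sort of $w$ is in $J$,}\\
\varnothing&\text{otherwise,}\end{cases}
\]
namely the double negation of any formula with the appropriate classical truth
table. We omit set braces, writing for example $[s]$ and $[0,s]$. The letters
$r$ and $s$ always range over the nonzero sorts $1,\dots,m$.

\begin{definition}\label{def:weak}
Let $A$ and $B$ be predicates.
\begin{anumerate}
\item The predicate $A\wto B$ consists at $w$ of the numbers $e$ satisfying the
following conditions.
\begin{description}
\item[(safe)] If $a\in A_w$ and $e\cdot a$ is defined, then $e\cdot a\in B_w$.
\item[(live)] If $a\in A_w$ and $w$ has sort $0$, then $e\cdot a$ is defined.
\end{description}
\item We say that $A$ \emph{weakly entails} $B$, written $A\wle B$, if some
number lies in $(A\wto B)_w$ for all $w$.
\item $B$ is \emph{proto-fibrant} if $A\wle B$ implies $A\leq B$ for all $A$. A
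\emph{proto-fibrant replacement} of $B$ is a proto-fibrant $\overline B$ with
$B\leq\overline B\wle B$.
\end{anumerate}
\end{definition}

Composition of partial functions shows that $\wle$ is a preorder, and it clearly
contains $\leq$. Part~(\textit{c}) is the analogue
of~\cite[Definition~7.1]{frey}, with the inclusion of $\leq$ into $\wle$ in the
place of the localization functor.

\begin{definition}
A \emph{sorted disjunction} is a predicate of the form
\[
E\;=\;([s_1]\to B_1)\vee\dots\vee([s_k]\to B_k)
\]
with $k\geq 1$ and nonzero sorts $s_i$. Relative to $E$, we say that the number
$\inj_i(x)$ has \emph{sort}~$s_i$.
\end{definition}

Since an implication with empty premise is realized by all numbers, we have the
following property of sorted disjunctions $E$.
\begin{description}
\item[(off)] A number of sort $s$ lies in $E_w$ whenever $w$ does not have sort
$s$.
\end{description}
In particular $E_w=\N$ if $w$ has sort $0$. We set
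\[
D\;=\;\neg[1]\vee\dots\vee\neg[m]\qquad\text{and}\qquad
Z\;=\;[1,\dots,m]\to D.
\]
Then $D$ is a sorted disjunction, and a number of sort $s$ lies in $D_w$
\emph{precisely} if $w$ does not have sort $s$. As $m\geq 2$, we can fix for
each $s$ a number $d_s$ whose sort relative to $D$ differs from $s$. It lies in
$D_w$ for all $w$ of sort $s$.

\begin{lemma}\label{lem:race}
If $D\leq B$, then there is a total recursive function $(f,z)\mapsto f^z$ such
that for all predicates $A$ and valuations $w$,
\[
f\in(A\wto B)_w\quad\text{and}\quad z\in Z_w\qquad\text{imply}\qquad
f^z\in(A\to B)_w.
\]
\end{lemma}
\begin{proof}
Let $\delta$ realize $D\leq B$, and let $f^z\cdot a$ be computed by racing
$f\cdot a$ against $\delta\cdot(z\cdot 0)$. Assume the two hypotheses, and let
$a\in A_w$. A result of the first computation is in $B_w$ by (safe). If $w$ has
nonzero sort, then $z\cdot 0$ is defined and in $D_w$, so the second computation
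terminates with a result in $B_w$. If $w$ has sort $0$, then the first
computation terminates by (live), and a result of the second is in $B_w$ since
$D_w=\N$.
\end{proof}

\begin{lemma}\label{lem:diagonal}
If $E$ is equivalent to a sorted disjunction, then $(Z\to E)\wle E$.
\end{lemma}
\begin{proof}
The claim is invariant under equivalence, so we may assume that $E$ is a sorted
disjunction. By the recursion theorem we can compute from each number $h$ an
index $z_h$ of the following program: on any input, compute $h\cdot z_h$, and
return $d_s$ if the result has sort $s$. We claim that an index of
$h\mapsto h\cdot z_h$ witnesses the weak entailment.

Let $h\in(Z\to E)_w$. If $w$ has sort $0$ then $Z_w=\N$, so $h\cdot z_h$ is
defined and in $E_w$. Otherwise assume that $h\cdot z_h$ is defined, and let $s$
be its sort. If $w$ does not have sort $s$, then $h\cdot z_h\in E_w$ by (off).
If $w$ has sort $s$, then $z_h$ computes the constant function with value
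$d_s\in D_w$. Hence $z_h\in Z_w$, and again $h\cdot z_h\in E_w$.
\end{proof}

\begin{proposition}\label{prop:replacement}
If $E$ is a sorted disjunction with $D\leq E$, then $Z\to E$ is a proto-fibrant
replacement of $E$. In particular, $A\wle E$ holds if and only if
$A\leq Z\to E$.
\end{proposition}
\begin{proof}
We have $E\leq(Z\to E)\wle E$ by Lemma~\ref{lem:diagonal}. If $A\wle(Z\to E)$,
it follows that $A\wle E$, say with witness $f$. By Lemma~\ref{lem:race}, the
function sending $a$ to an index of $z\mapsto f^z\cdot a$ then realizes
$A\leq Z\to E$.
\end{proof}

\section{The formula of a sorted theory}\label{sec:formula}

We consider $\forall\exists$-theories in a language with $m$ sorts and only one
variable of each sort.

\begin{definition}
A \emph{sorted theory} $T$ consists of the following finite data.
\begin{itemize}
\item Relation symbols $R$, each with a nonempty \emph{arity}
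$|R|\subseteq\{1,\dots,m\}$. The \emph{literals} are the expressions $R$ and
$\neg R$, both of arity $|R|$.
\item \emph{Constraints}, which are nonempty lists $C=(\ell_1,\dots,\ell_k)$ of
literals. We set $|C|=|\ell_1|\cup\dots\cup|\ell_k|$.
\item \emph{Demands}, which are pairs $(R,s)$ with $s\in|R|$.
\end{itemize}
A \emph{structure} is given by possibly empty sets $M_1,\dots,M_m$ and relations
$R^M\subseteq M_{|R|}$, where $M_J=\prod_{s\in J}M_s$. A tuple $x\in M_J$
\emph{satisfies} a literal $\ell$ with $|\ell|\subseteq J$ if $\ell$ holds of
the restriction of $x$ to $|\ell|$. The structure is a \emph{model} if
\begin{itemize}
\item for each constraint $C$, no tuple in $M_{|C|}$ satisfies all literals of
$C$, and
\item for each demand $(R,s)$, every tuple in $M_{|R|\setminus\{s\}}$ extends to
an element of $R^M$.
\end{itemize}
A model is \emph{recursive} if all $M_s$ are equal to $\N$ and all $R^M$ are
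recursive.
\end{definition}

The \emph{terms} of $T$ are its closed Skolem terms. They are generated by a
single rule: each demand $(R,s)$, together with a family of terms $u_r$ of sort
$r$ for $r\in|R|\setminus\{s\}$, gives a new term $u$ of sort $s$. An
\emph{atom} is a relation symbol $R$ together with an argument term of each sort
in $|R|$. The \emph{defining atom} of the term $u$ above is $R$ with the
arguments $u_r$ and $u$. An \emph{instance} of a constraint $C$ is a choice of
an argument term of each sort in $|C|$. An assignment of truth values to atoms
\emph{violates} the instance if it makes all its literals true.

The following is Herbrand's theorem in this setting.

\begin{lemma}\label{lem:herbrand}
If $T$ has no model, then there is a list $u_1,\dots,u_n$ of distinct terms,
each preceded by its proper subterms, with the following property. Every
assignment of truth values to the atoms over $u_1,\dots,u_n$ which makes the $n$
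defining atoms true violates a constraint instance over $u_1,\dots,u_n$.
\end{lemma}
\begin{proof}
Otherwise propositional compactness gives an assignment to all atoms which makes
all defining atoms true and violates no instance. This is a model on the sets of
terms.
\end{proof}

\begin{definition}\label{def:formula}
Let $T$ be a sorted theory. Besides $a_1,\dots,a_m$ we use variables $p$ and
$g$, and a variable $q_\ell$ for each literal $\ell$. We set
\[
P_s=[0,s]\to p,\qquad P_J=\bigwedge_{s\in J}P_s,\qquad
G_s=[s]\to g,\qquad G=G_1\vee\dots\vee G_m.
\]
The \emph{hypotheses} of $T$ are the following formulas, one for each relation
symbol $R$, each constraint $(\ell_1,\dots,\ell_k)$, and each demand $(R,s)$,
respectively.
\begin{description}
\item[(dec)] $P_{|R|}\;\to\;q_R\vee q_{\neg R}\vee D$
\item[(con)] $q_{\ell_1}\wedge\dots\wedge q_{\ell_k}\;\to\;D$
\item[(dem)] $P_{|R|\setminus\{s\}}\wedge(P_s\to q_{\neg R}\vee D)\;\to\;
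G_s\vee D$
\end{description}
We write $\Gamma_T$ for their conjunction, and define
\[
\varphi_T\;=\;\Gamma_T\to(Z\to G).
\]
\end{definition}

\begin{remarks}\label{rem:formula}
\begin{anumerate}
\item Informally, a realizer of $P_s$ is an element of sort $s$, a realizer of
$q_\ell$ is a tuple satisfying $\ell$, and $D$ and $G_s$ play the role of
falsity. Then (dec) says that $R$ is decidable, and (dem) says that not all
elements of sort $s$ satisfy $\neg R$.
\item\label{rem:formula-d} Where $D$ occurs in a larger disjunction we count it
as one disjunct. The formula $G$ is a sorted disjunction, and $G_s\vee D$ is
equivalent to one. Moreover $D$ entails $G$, $q_{\neg R}\vee D$, and the
conclusions of all hypotheses, so that Lemma~\ref{lem:race} applies to these
formulas.
\end{anumerate}
\end{remarks}

\section{Refutations from recursive models}\label{sec:refute}

In this section $T$ is a sorted theory with a fixed recursive model. We identify
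tuples of numbers with their codes, and define valuations $o$ and $w_{s,i}$, for
$i\in\N$, by the following table.
\[
\begin{array}{c|c|c}
 & o & w_{s,i}\\\hline
a_r & \varnothing & \N\text{ if }r=s,\text{ and }\varnothing\text{ otherwise}\\
p & \N & \{i\}\\
g & \N & \N\setminus\{i\}\\
q_\ell & \{x\in\N^{|\ell|}\mid x\text{ satisfies }\ell\}
 & \{x\in o(q_\ell)\mid\text{if }s\in|\ell|\text{ then }x_s=i\}
\end{array}
\]
All other variables are sent to $\varnothing$. Then $o$ has sort $0$ and
$w_{s,i}$ has sort $s$. We write $W$ for the set of these valuations.

\begin{lemma}\label{lem:hypotheses}
For each hypothesis $A\to B$ of $T$ there is a number which lies in
$(A\wto B)_w$ for all $w\in W$.
\end{lemma}
\begin{proof}
We use two observations about $P_r$. Firstly, if $b\in(P_r)_w$, then $b\cdot 0$
is defined if $w=o$, and equals $i$ if $w=w_{r,i}$. Secondly,
$\hat t\in(P_r)_w$ unless $w=w_{r,i}$ with $i\neq t$.

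\medskip

\emph{Ad (dec).} Given $(b_r)_{r\in|R|}$, compute the tuple $x$ with entries
$x_r=b_r\cdot 0$. Return $\inj_1(x)$ if $x$ satisfies $R$, and $\inj_2(x)$
otherwise. Both (safe) and (live) follow from the first observation.

\medskip

\emph{Ad (con).} Given tuples $x^1,\dots,x^k$, look for a sort $r$ at which two
of them have different entries, and return $\inj_r(0)$. Assume that the input
lies in $A_w$. Then each $x^j$ satisfies $\ell_j$, so the sort $r$ exists:
otherwise the union of the $x^j$ would be a tuple satisfying all literals of the
constraint. Moreover $w$ is not of the form $w_{r,i}$, since in that case all
entries at $r$ would equal $i$. Thus $\inj_r(0)\in D_w$.

\medskip

\emph{Ad (dem).} Given $(b_r)_{r\in|R|\setminus\{s\}}$ and $f$, compute the
numbers $x_r=b_r\cdot 0$, and search for a $t$ such that setting $x_s=t$ gives a
tuple $x$ satisfying $R$. Then compute $y=f\cdot\hat t$, and distinguish three
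cases.
\begin{enumerate}
\item If $y=\inj_2(d)$ where $d$ has a sort $r\neq s$, return $\inj_2(d)$.
\item If $y=\inj_1(x')$ where $x'\in\N^{|R|}$ and $x'_r\neq x_r$ for some
$r\neq s$, return $\inj_2(\inj_r(0))$ for the least such $r$.
\item Otherwise return $\inj_1(\hat t)$.
\end{enumerate}
The number $t$ exists since the model meets the demand, and (live) follows from
the two observations. For (safe), assume that the input lies in $A_w$ and that
the output is defined but not in $(G_s\vee D)_w$.

In the first two cases this means that $w=w_{r,i}$ for some $i$. Then
$\hat t\in(P_s)_w$, and therefore $y\in(q_{\neg R}\vee D)_w$. In the first case
this is impossible since $d\notin D_w$. In the second case it is impossible
since it gives $x'_r=i=x_r$.

In the third case we must have $w=w_{s,t}$. Again $\hat t\in(P_s)_w$, and
therefore $y\in(q_{\neg R}\vee D)_w$. If $y=\inj_2(d)$ then $d$ does not have
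sort $s$, and we would be in the first case. So $y=\inj_1(x')$, where $x'$
satisfies $\neg R$ and $x'_s=t$. As we are not in the second case we have
$x'=x$, which contradicts the choice of $t$.
\end{proof}

\begin{proposition}\label{prop:refute}
If $T$ has a recursive model, then $\varphi_T\notin\Lkl$.
\end{proposition}
\begin{proof}
Applying Lemma~\ref{lem:race} to the numbers from Lemma~\ref{lem:hypotheses}, we
get a total recursive function $c$ such that $c(z)\in(\Gamma_T)_w$ whenever
$w\in W$ and $z\in Z_w$.

We define a sequence of valuations in $W$ by reading $n\cdot 0$ as a candidate
realizer of the disjunction $G$:
\[
w_n=\begin{cases}
o&\text{if $n\cdot 0$ is undefined,}\\
w_{s,i}&\text{if $n\cdot 0=\inj_s(x)$ and $x\cdot 0=i$,}\\
w_{s,0}&\text{if $n\cdot 0=\inj_s(x)$ and $x\cdot 0$ is undefined.}
\end{cases}
\]
This sequence is arithmetical. If $n\cdot 0=\inj_s(x)$, then $w_n$ has sort $s$
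and $x\cdot 0$ is undefined or outside of $w_n(g)$. Hence
\begin{equation}\label{eq:never}
n\cdot 0\notin G_{w_n}\qquad\text{whenever $n\cdot 0$ is defined.}
\end{equation}
Let $z_n$ be an index, computed from $n$, of the program which on any input
computes $n\cdot 0$ and returns $d_s$ if the result is of the form $\inj_s(x)$.
Then $z_n\in Z_{w_n}$ for all $n$; in the case $w_n=o$ this holds because
$Z_o=\N$.

Now assume that $\varphi_T\in\Lkl$, and let $e$ be as in Lemma~\ref{lem:arith}.
Then
\[
F(n)\;=\;(e(n)\cdot c(z_n))\cdot z_n
\]
is a total recursive function with $F(n)\in G_{w_n}$ for all $n$. By the
recursion theorem there is an $n$ with $n\cdot 0=F(n)$, which
contradicts~\eqref{eq:never}.
\end{proof}

\section{Realizers from inconsistent theories}\label{sec:realize}

In this section $T$ is a sorted theory without models. We fix a list
$u_1,\dots,u_n$ as in Lemma~\ref{lem:herbrand}, and write $s_i$ for the sort of
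$u_i$ and $\alpha_i$ for its defining atom. The \emph{support} of an atom or
constraint instance over this list is the set of all $i$ such that $u_i$ is one
of its arguments. Distinct indices $i$ in a support have distinct sorts $s_i$.

We construct a witness of $\Gamma_T\wle G$ which tries out numbers
$t_1,\dots,t_n$ as interpretations of the terms, one after the other. Each
attempt reports a \emph{verdict}, which either gives a realizer of $G$ or rules
out one of the $t_i$.

\begin{definition}
Let $0\leq k\leq n$, let $\vec t=(t_1,\dots,t_k)$ be a list of numbers, and let
$w$ be a valuation. Let $I\subseteq\{1,\dots,k\}$ be a set on which
$i\mapsto s_i$ is injective.
\begin{anumerate}
\item We write $\hat t_I$ for the tuple of the $\hat t_i$ with $i\in I$, ordered
by sort. We call $\vec t$ \emph{$I$-valid at $w$} if $\hat t_i\in(P_{s_i})_w$
for all $i\in I$. Equivalently, $t_i\in w(p)$ for those $i\in I$ for which $w$
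has sort $0$ or $s_i$.
\item A \emph{$k$-verdict} is an expression $\acc(x)$ with $x\in\N$, or
$\rej(i)$ with $1\leq i\leq k$. The verdict $\acc(x)$ is \emph{correct} for
$\vec t$ at $w$ if $x\in G_w$. The verdict $\rej(i)$ is \emph{correct} for
$\vec t$ at $w$ if $w$ does not have sort $s_i$, or $t_i\notin w(p)$.
\item For a number $d$ of sort $r$ relative to $D$, we define the $k$-verdict
\[
v_I(d)=\begin{cases}
\rej(i)&\text{if $i\in I$ and $s_i=r$,}\\
\acc(\inj_r(0))&\text{if there is no such $i$.}
\end{cases}
\]
\end{anumerate}
\end{definition}

Note that at valuations of sort $0$ all verdicts are correct.

\begin{lemma}\label{lem:verdict}
If $d\in D_w$, or if $\vec t$ is not $I$-valid at $w$, then $v_I(d)$ is correct
for $\vec t$ at $w$.
\end{lemma}
\begin{proof}
Let $r$ be the sort of $d$. If $w$ does not have sort $r$, then $v_I(d)$ is
correct by definition or by (off). If $w$ has sort $r$, then $d\notin D_w$, so
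$\vec t$ is not $I$-valid at $w$. This means that there is an $i\in I$ with
$s_i=r$ and $t_i\notin w(p)$, and then $v_I(d)=\rej(i)$ is correct.
\end{proof}

A realizer $\gamma$ of $\Gamma_T$ has components $\gamma_R$, $\gamma_C$ and
$\gamma_{R,s}$ for the hypotheses (dec), (con) and (dem). For an atom $\alpha$
with relation symbol $R$ and support $I\subseteq\{1,\dots,k\}$ we set
\[
\ask(\gamma,\vec t,\alpha)\;=\;\gamma_R\cdot\hat t_I.
\]
This depends only on the $t_i$ with $i\in I$. If $\gamma\in(\Gamma_T)_w$ and
$\vec t$ is $I$-valid at $w$, then it is defined and lies in
$(q_R\vee q_{\neg R}\vee D)_w$.

\begin{lemma}\label{lem:run}
For $0\leq k\leq n$ there are partial recursive functions $\run_k$, with
$k$-verdicts as values, such that the following hold for all valuations $w$, all
$\gamma\in(\Gamma_T)_w$, and all $\vec t\in\N^k$.
\begin{description}
\item[(sound)] If $\run_k(\gamma,\vec t)$ is defined, then it is correct for
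$\vec t$ at $w$.
\item[(term)] Assume that $w$ has sort $0$, and that for all $i\leq k$ we have
$t_i\in w(p)$ and $\ask(\gamma,\vec t,\alpha_i)$ is of the form $\inj_1(x)$.
Then $\run_k(\gamma,\vec t)$ is defined.
\end{description}
\end{lemma}
\begin{proof}
We proceed by downward induction on $k$.

\medskip

\emph{The case $k=n$.} Compute $\ask(\gamma,\vec t,\alpha)$ for all of the
finitely many atoms $\alpha$ over $u_1,\dots,u_n$. If one of the results is of
the form $\inj_3(d)$, return $v_I(d)$, where $I$ is the support of that atom.
Otherwise call an atom true if its result is of the form $\inj_1(x)$, and false
if it is of the form $\inj_2(x)$. Look for an instance of a constraint $C$ which
is violated by this assignment, and diverge if there is none. Apply $\gamma_C$
to the tuple of the numbers $x$ belonging to the literals of the instance. If
the result is $d$, return $v_I(d)$, where $I$ is the support of the instance.

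For both ways of returning a verdict, $I$-validity of $\vec t$ at $w$ implies
$d\in D_w$. For the first this is immediate. For the second, the supports of the
atoms of the instance are contained in $I$, so the numbers $x$ lie in the
respective sets $w(q_\ell)$, and $\gamma_C$ realizes (con) at $w$. Thus (sound)
follows from Lemma~\ref{lem:verdict}.

Under the assumptions of (term), $\vec t$ is $I$-valid at $w$ for all supports
$I$, so that all the applications above are defined. If no result is of the form
$\inj_3(d)$, then the assignment makes all defining atoms true, and a violated
instance exists by Lemma~\ref{lem:herbrand}.

\medskip

\emph{Construction for $k<n$.} Let $u_{k+1}$ arise from the demand $(R,s)$, and
let $I\cup\{k+1\}$ be the support of $\alpha_{k+1}$, where
$I\subseteq\{1,\dots,k\}$. The sorts of the indices in $I$ are the elements of
$|R|\setminus\{s\}$. Given $\gamma$ and $\vec t$, we define a partial function
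of $t\in\N$ by
\[
\step(t)=\begin{cases}
\run_{k+1}(\gamma,(\vec t,t))
 &\text{if }\ask(\gamma,(\vec t,t),\alpha_{k+1})=\inj_1(x),\\
\no(x)&\text{if }\ask(\gamma,(\vec t,t),\alpha_{k+1})=\inj_2(x),\\
v_{I\cup\{k+1\}}(d)&\text{if }\ask(\gamma,(\vec t,t),\alpha_{k+1})=\inj_3(d),
\end{cases}
\]
where $\no$ is a new label. A value of $\step$ is either of the form $\no(x)$,
or $\rej(k+1)$, or a $k$-verdict. Let $f$ be an index with
\[
f\cdot b=\begin{cases}
\inj_1(x)&\text{if }\step(b\cdot 0)=\no(x),\\
\inj_2(\inj_s(0))&\text{if }\step(b\cdot 0)=\rej(k+1),\\
\text{undefined}&\text{otherwise.}
\end{cases}
\]
With $f^z$ as in Lemma~\ref{lem:race} for $B=q_{\neg R}\vee D$, let $h$ be an
index with
\[
h\cdot z\;=\;\gamma_{R,s}\cdot\langle\hat t_I,f^z\rangle.
\]
Both $f$ and $h$ can be computed from $\gamma$ and $\vec t$. Finally, let $\rho$
be a witness of $(Z\to G_s\vee D)\wle G_s\vee D$, which exists by
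Lemma~\ref{lem:diagonal}. We define $\run_k(\gamma,\vec t)$ by racing the
following two computations.
\begin{description}
\item[(search)] Run $\step(t)$ for all $t\in\N$ in parallel, and return the
first value that is a $k$-verdict.
\item[(call)] Compute $\rho\cdot h$. Return $\acc(\inj_s(x))$ if the result is
$\inj_1(x)$, and $v_I(d)$ if it is $\inj_2(d)$.
\end{description}

For the verification let $\gamma\in(\Gamma_T)_w$. We first establish three
facts.
\begin{enumerate}
\item\label{it:step} \emph{For every $t\in\N$, if $\step(t)$ is a verdict, then
it is correct for $(\vec t,t)$ at $w$.} In the first clause of the definition of
$\step$ this is the induction hypothesis, and in the third clause it follows
from Lemma~\ref{lem:verdict}.
\item\label{it:safe} \emph{If $\vec t$ is $I$-valid at $w$, then $f$ satisfies
(safe) for $P_s\wto q_{\neg R}\vee D$ at $w$.} Let $b\in(P_s)_w$ be such that
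$f\cdot b$ is defined, and let $t=b\cdot 0$. If $w$ has sort $0$ or $s$, then
$t\in w(p)$. Hence $(\vec t,t)$ is $(I\cup\{k+1\})$-valid at $w$. If
$\step(t)=\no(x)$, it follows that $x\in w(q_{\neg R})$. If
$\step(t)=\rej(k+1)$, it follows from fact~\ref{it:step} that $w$ does not have
sort $s$, so that $\inj_s(0)\in D_w$.
\item\label{it:h} \emph{If $\vec t$ is $I$-valid at $w$ and $f$ also satisfies
(live) at $w$, then $h\in(Z\to G_s\vee D)_w$.} This follows from
fact~\ref{it:safe} and Lemma~\ref{lem:race}, since $\gamma_{R,s}$ realizes (dem)
at $w$.
\end{enumerate}

\emph{Ad (sound).} The correctness of a $k$-verdict for $(\vec t,t)$ does not
depend on $t$, so a result of (search) is correct by fact~\ref{it:step}. For
(call), assume that $\rho\cdot h$ is defined. We may also assume that $w$ has
nonzero sort, and then (live) is vacuous. By fact~\ref{it:h} and (safe) for
$\rho$ we get
\[
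\rho\cdot h\in(G_s\vee D)_w\qquad\text{if $\vec t$ is $I$-valid at $w$.}
\]
If $\rho\cdot h=\inj_2(d)$, then $v_I(d)$ is correct by Lemma~\ref{lem:verdict}.
Assume that $\rho\cdot h=\inj_1(x)$. If $w$ does not have sort $s$, then
$\inj_s(x)\in G_w$ by (off). If $w$ has sort $s$, then $\vec t$ is $I$-valid at
$w$ because no index in $I$ has sort $s$. Thus $x\in(G_s)_w$, and again
$\inj_s(x)\in G_w$.

\medskip

\emph{Ad (term).} Under the assumptions, $\vec t$ is $I$-valid at $w$. For
$t\in w(p)$ the number $\ask(\gamma,(\vec t,t),\alpha_{k+1})$ is defined, and if
it is of the form $\inj_1(x)$, then $(\vec t,t)$ satisfies the assumptions of
(term) for $k+1$. Therefore $\step(t)$ is defined for all $t\in w(p)$. If one of
these values is a $k$-verdict, then (search) terminates. Otherwise $f\cdot b$ is
defined for all $b\in(P_s)_w$, which is (live) for $f$. Then
$h\in(Z\to G_s\vee D)_w$ by fact~\ref{it:h}, and (call) terminates by (live) for
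$\rho$.
\end{proof}

\begin{proposition}\label{prop:realize}
If $T$ has no model, then $\varphi_T\in\Leff$.
\end{proposition}
\begin{proof}
Every $0$-verdict has the form $\acc(x)$. By Lemma~\ref{lem:run}, the partial
function sending $\gamma$ to the $x$ with $\run_0(\gamma)=\acc(x)$ witnesses
$\Gamma_T\wle G$. Proposition~\ref{prop:replacement} now gives
$\Gamma_T\leq Z\to G$.
\end{proof}

\begin{remark}
The predicate $p$ is the existential image of the singleton-valued predicate
$(w,t)\mapsto\{t\}$ on the set of pairs with $t\in w(p)$, which is
\emph{$\exists$-prime} in the sense of~\cite[Section~6]{frey}. The proof of
Lemma~\ref{lem:run} depends on passing from $p$ to the individual realizers $t$
in this way. A realizer of (dec) may select different disjuncts for different
realizers of its premise, and it is this dependence that supplies the relations
to which Lemma~\ref{lem:herbrand} is applied.
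\end{remark}

\section{Undecidability}

A \emph{tiling system} consists of a finite set $\Theta$, relations
$H,V\subseteq\Theta\times\Theta$, and an element $\theta_0\in\Theta$. A
\emph{tiling} is a map $\tau:\N\times\N\to\Theta$ with $\tau(0,0)=\theta_0$ and
\[
(\tau(i,j),\tau(i+1,j))\in H,\qquad(\tau(i,j),\tau(i,j+1))\in V
\]
for all $i,j$. We consider deterministic Turing machines which start on a blank
one-way infinite tape in a non-halting state, and never move off the left end of
the tape.

\begin{lemma}\label{lem:theory}
From a Turing machine $K$ one can compute a sorted theory $T_K$ with four sorts,
which has no model if $K$ halts, and has a recursive model otherwise.
\end{lemma}
\begin{proof}
We first recall the usual passage to tilings. Let $c(i,j)$ be the content of
cell $i$ at time $j$, including the state if the head is on that cell, and let
$c(-1,j)$ be a new symbol $\#$. There is a finite function $\delta$, computable
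from $K$, such that $c(i,j+1)=\delta(c(i-1,j),c(i,j),c(i+1,j))$ as long as $K$
has not halted. Let $\Theta$ consist of the quadruples $(x,y,z,\varepsilon)$,
where $x,y,z$ are cell contents or $\#$, none of them contains a halting state,
and $\varepsilon\in\{0,1\}$. We relate $(x,y,z,\varepsilon)$ to
$(x',y',z',\varepsilon')$
\begin{itemize}
\item by $H$ if $x'=y$, $y'=z$, $\varepsilon'=\varepsilon$, and $z'$ is blank in
case $\varepsilon=1$, and
\item by $V$ if $y'=\delta(x,y,z)$, and $x'=\#$ in case $x=\#$.
\end{itemize}
Let $\theta_0=(\#,c(0,0),c(1,0),1)$. By induction on $j$, the first three
components of $\tau(i,j)$ in any tiling are $c(i-1,j)$, $c(i,j)$ and $c(i+1,j)$.
So there is no tiling if $K$ halts. If $K$ does not halt, then these components,
with $\varepsilon=1$ precisely for $j=0$, give a primitive recursive tiling.

The theory $T_K$ uses sorts $r\in\{1,2\}$ for columns and $s\in\{3,4\}$ for
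rows. We write $r'$ and $s'$ for the other sort in the respective pair. The
relation symbols are $A$ of arity $\{1\}$, $B$ of arity $\{3\}$, $N_r$ of arity
$\{1,2\}$, $N_s$ of arity $\{3,4\}$, and $Q^\theta_{rs}$ of arity $\{r,s\}$ for
$\theta\in\Theta$. The demands are
\[
(A,1),\qquad(B,3),\qquad(N_r,r'),\qquad(N_s,s'),
\]
and the constraints are
\begin{align*}
&(\neg Q^\theta_{rs})_{\theta\in\Theta},\\
&(A,\,B,\,Q^\theta_{13})&&\text{for }\theta\neq\theta_0,\\
&(N_r,\,Q^\theta_{rs},\,Q^{\eta}_{r's})&&\text{for }(\theta,\eta)\notin H,\\
&(N_s,\,Q^\theta_{rs},\,Q^{\eta}_{rs'})&&\text{for }(\theta,\eta)\notin V.
\end{align*}

In a model, the demands give elements $x_0,x_1,\dots$ of the alternating sorts
$1,2,1,\dots$, such that $A$ holds of $x_0$, and $N_r$ holds of $x_i$ and
$x_{i+1}$ when $x_i$ has sort $r$. Likewise we get $y_0,y_1,\dots$ of the sorts
$3,4,3,\dots$, starting in $B$. By the first constraint we can choose for all
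$i,j$ a tile $\theta=\tau(i,j)$ such that the appropriate $Q^\theta_{rs}$ holds
of $x_i$ and $y_j$. By the other constraints $\tau$ is a tiling.

Conversely, a recursive tiling $\tau$ gives a recursive model, in which $A$ and
$B$ are $\{0\}$, $N_r$ is the relation $x_{r'}=x_r+1$, $N_s$ is the relation
$x_{s'}=x_s+1$, and $Q^\theta_{rs}$ is the relation $\tau(x_r,x_s)=\theta$.
\end{proof}

\begin{theorem}\label{thm:main}
Every set $L$ of propositional formulas with $\Leff\subseteq L\subseteq\Lkl$ is
$\Sigma^0_1$-hard under many-one reductions. In particular, the following are
undecidable:
\begin{inumerate}
\item the set of realizable propositional formulas,
\item the sets of effectively and of uniformly realizable propositional
formulas,
\item the propositional logic of the effective topos.
\end{inumerate}
\end{theorem}
\begin{proof}
The formula $\varphi_{T_K}$ can be computed from $K$. By Lemma~\ref{lem:theory}
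and Propositions~\ref{prop:realize} and~\ref{prop:refute}, it lies in $\Leff$ if
$K$ halts, and outside of $\Lkl$ otherwise. The listed sets lie between $\Leff$
and $\Lkl$ by Remark~\ref{rem:variants}.
\end{proof}

The \emph{propositional logic} of an arithmetical theory $U$ is the set of
formulas all of whose arithmetical instances are provable in $U$. For Heyting
arithmetic $\HA$ this is intuitionistic logic, by de~Jongh's theorem;
see~\cite{djvv} for a survey of such results. \emph{Markov's arithmetic} $\MA$
is the extension of $\HA$ by Markov's principle $\MP$ and the extended Church's
thesis $\ECT$.

\begin{theorem}\label{thm:ma}
The propositional logic of every consistent extension $U$ of $\MA$ is
undecidable.
\end{theorem}
\begin{proof}
We use two facts from~\cite[Section~3.2]{troelstra}: the formula `$x$ realizes
$\psi$' is equivalent in $\HA$ to an almost negative one, and $\HA+\ECT$ proves
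that $\psi$ holds if and only if it has a realizer. Under $\MP$, almost negative
formulas are equivalent to their negative translations. It follows that $\MA$
proves a sentence $\psi$ whenever Peano arithmetic $\PA$ proves for some numeral
that it realizes~$\psi$.

For $e\in\N$, let $K_e$ be a machine which computes $e\cdot e$, halts if the
result is $0$, and enters a fixed loop if there is another result. Write
$\varphi_e$ for the formula of $T_{K_e}$.

Assume that $e\cdot e=0$, and consider an arithmetical instance of $\varphi_e$.
Its sets of realizers form a valuation $w$ which is arithmetically definable
from the free variables. For a fixed list $u_1,\dots,u_n$, the proof of
Proposition~\ref{prop:realize} consists of finitely many elementary steps about
explicit indices and this one valuation, and so it can be carried out in $\PA$.
Thus $\MA$ proves the instance, and $\varphi_e$ is in the logic of $U$.

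Assume that $e\cdot e=1$. Then $\PA$ proves that $K_e$ does not halt, and hence
that the primitive recursive structure from Lemma~\ref{lem:theory} is a model.
The arguments of Lemma~\ref{lem:arith} and Section~\ref{sec:refute} refer only
to arithmetically defined families of valuations, and can also be carried out in
$\PA$. They show for an explicit instance $\psi(n)$ of $\varphi_e$ that
$\forall n\,\psi(n)$ has no realizer, or in other words that $0$ realizes
$\neg\forall n\,\psi(n)$. Thus $\MA$ proves this negation, and since $U$ is
consistent, $\varphi_e$ is not in the logic of $U$.

A decision procedure for the logic of $U$ would therefore separate the
recursively inseparable sets $\{e\mid e\cdot e=0\}$ and $\{e\mid e\cdot e=1\}$.
\end{proof}

\begin{remark}
By Theorem~\ref{thm:main}, the \emph{unrealizable} propositional formulas cannot
be recursively enumerated. In particular, none of the logics between $\Leff$ and
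$\Lkl$ is the logic of a recursively enumerable class of finite Kripke frames,
and none is both finitely axiomatizable and complete for its finite frames.
Whether these logics are recursively axiomatizable is left open.
\end{remark}

\end{document}
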